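\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Nb}{\overline N}

\begin{document}

\title[Elliptic Fekete points are log-balanced]{Elliptic Fekete points are log-balanced: separation, conditioning, and second-order Riesz energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d$ points minimize the logarithmic energy on the sphere. We prove that the product of the distances from any one of them to the others is of order $\sqrt d\,(4/e)^{d/2}$, with universal constants. This settles both of Etayo's problems on log-balancedness. It also shows that the associated polynomials have condition number of the optimal order $\sqrt d$, where Shub and Smale obtained $O(d)$. The points have $L^2$ cap discrepancy of the optimal order $d^{-3/4}$, and they are $\sqrt{8/d}$-separated, with the best constant valid for all $d$. Using in addition the recently announced universal optimality of the triangular lattice, we show that they are optimal to second order for every Riesz energy with $-2<s\le2$, with the constants conjectured by Brauchart, Hardin and Saff.
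\end{abstract}

\maketitle

\section{Introduction}

We sharpen the estimates for elliptic Fekete points in Etayo's paper \cite{Et26} and answer the two questions left open there.

\subsection{Notation and energies}

We follow the notation of \cite{Et26}. Let $\sigma$ be the uniform probability measure on $\Sph$, and let $\omega_d=\{\hat z_1,\dots,\hat z_d\}\subset\Sph$ consist of $d\ge2$ distinct points. For $s\ne0$, put
\[
E_{\log}(\omega_d)=-\sum_{i\ne j}\log\|\hat z_i-\hat z_j\|,\qquad
U_{s,i}=\sum_{j\ne i}\|\hat z_i-\hat z_j\|^{-s},\qquad
E_s(\omega_d)=\sum_iU_{s,i}.
\]
The $\sigma$-means of the two kernels are $\kappa=\frac12-\log2$ and, for $s<2$, $V_s=2^{1-s}/(2-s)$. We also set
\[
H(p)=\prod_j\|p-\hat z_j\|,\quad
\mathcal Q(\omega_d)=\max_{\Sph}H,\quad
I_d=\int H^2\dd\sigma,\quad
P_i=\prod_{j\ne i}\|\hat z_i-\hat z_j\|.
\]
The least chordal distance between two nodes is $\delta(\omega_d)$. The $L^2$ cap discrepancy $D_2$ is normalized so that Stolarsky's identity \cite{St} reads
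\begin{equation}\label{stol}
4D_2(\omega_d)^2=\tfrac43-d^{-2}E_{-1}(\omega_d).
\end{equation}
Constants in $O$, $\lesssim$ and $\asymp$ are universal unless a subscript says otherwise.

A minimizer of $E_{\log}$ is an \emph{elliptic Fekete configuration}. We use two known facts about these. The first is the covering bound of Lev and Ortega-Cerd\`a \cite[Lemma~5]{LO}, stated for the sphere in \cite[Theorem~2.2]{Et26}:
\begin{equation}\label{cover}
\dist(p,\omega_d):=\min_j\|p-\hat z_j\|\lesssim d^{-1/2},\qquad p\in\Sph.
\end{equation}
The second, due to B\'etermin and Sandier \cite[Theorem~1.5]{BS}, is
\begin{equation}\label{BS}
E_{\log}(\omega_d)=\kappa d^2-\tfrac12d\log d+C_{\log}d+o(d),\qquad C_{\log}\le C_{\rm conj}.
\end{equation}
Here $C_{\rm conj}=\zeta_\Lambda'(0)+\frac12\log4\pi=-0.055605\ldots$, where $\Lambda$ is the triangular lattice of covolume one and $\zeta_\Lambda(s)$ is the analytic continuation of $\sum_{v\in\Lambda\setminus\{0\}}|v|^{-s}$.

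\subsection{Log-balancedness and conditioning}

A family of configurations is \emph{log-balanced} if $P_i$ stays between two constant multiples of $\sqrt d\,e^{-\kappa d}$, for all $i$ and $d$. Problems~1.3 and~1.4 of \cite{Et26} ask whether some Fekete family has this property, and whether all do. The estimate proved there is $e^{-\kappa d}\lesssim P_i\lesssim d\,e^{-\kappa d}$.

Let $f$ be a polynomial whose roots $z_i$ are the stereographic images of the nodes. Its normalized Shub--Smale condition number at $z_i$ is
\begin{equation}\label{cond}
\mu(f,z_i)=\frac{\sqrt{d(d+1)}}2\,\frac{I_d^{1/2}}{P_i};
\end{equation}
see \cite{ShS} and \cite[Proposition~2.1]{Et21}. The maximum $\mu(f)$ over the roots is always $\gtrsim\sqrt d$, and explicit polynomials attain this order \cite{BEMO}. For Fekete configurations, Shub and Smale \cite{ShS} proved $\mu(f)\lesssim d$, and \cite{Et26} gives $\mu(f,z_i)\gtrsim\sqrt{\log d}$ at each root.

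\subsection{Scope and organization}

The central result is Theorem~\ref{T:lin}: the quadrature error of a smooth bump function decays like a power of the number of nodes under it. The logarithmic and Riesz kernels are superpositions of such bumps, and the errors can be summed over all scales.

Planar relatives of this theorem are known for Coulomb gases in a confining potential. Lebl\'e and Serfaty \cite[Theorem~3]{LS} find the limit of the fluctuations for energy minimizers, and Serfaty \cite{Ser} obtains quantitative results in the bulk at very low temperature, down to the microscopic scale. From this literature we take the Ward identity \cite{AHM,LS}, and the electric formulation with its screening procedure \cite{SS,RNS,AS}. In place of the energy expansions used there, we make a direct comparison on the sphere. We shear a rectangle of the configuration, cut off the overhanging triangle, and insert it on the opposite side. This gains energy proportional to the area times the square of the mean stress, and costs only the length of the seams.

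Theorem~\ref{T:sharp} relies on a theorem from the preprint \cite{OAI}, which we have not verified. No other result here depends on it. We do not determine the best exponent in Theorem~\ref{T:lin}, nor the asymptotic behavior of $\sqrt d\,\delta(\omega_d)$.

Section~\ref{S:main} contains the statements, Section~\ref{S:el} sets up the electrostatic picture, and Section~\ref{S:proofs} contains the proofs.

\section{Main results}\label{S:main}

\subsection{Separation and linear statistics}

\begin{theorem}\label{T:sep}
Every elliptic Fekete configuration satisfies
\[
\delta(\omega_d)\ge\frac{2\sqrt{2d-3}}{d-1}\ge\frac{2\sqrt2}{\sqrt d}.
\]
Every local minimizer of $E_{\log}$ satisfies $\delta(\omega_d)\ge\sqrt{20/(3d-1)}$.
\end{theorem}

Dragnev \cite{Dr} proved $\delta\ge2/\sqrt{d-1}$, and \cite[Corollary~2.5]{Et26} gives $\delta\ge\alpha/\sqrt d$ with an unspecified universal $\alpha>2$. Our first inequality is an equality for $d=2,3$. The case $d=2$ shows that $2\sqrt2$ is the largest possible $\alpha$. For local minimizers, the leading constant $2$ of \cite[Theorem~2.4]{Et26} becomes $\sqrt{20/3}=2.58\ldots$. The proof is in Section~\ref{P:sep}.

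\begin{theorem}\label{T:lin}
Let $\omega_d$ be an elliptic Fekete configuration and $0<r\le\pi$. Suppose that $\xi\in C^4(\Sph)$ is supported in a cap of geodesic radius $r$ and that $|\nabla^k\xi|\le r^{-k}$ for $0\le k\le4$. Then
\[
\Bigl|\sum_{i=1}^d\xi(\hat z_i)-d\int\xi\dd\sigma\Bigr|\lesssim(1+r\sqrt d)^{-1/2}.
\]
\end{theorem}

The counting estimate of \cite{LO}, used in \cite{Et26}, gives $O(1+r\sqrt d)$ here. The proof is in Section~\ref{P:lin}.

\subsection{Products, polarization and conditioning}

\begin{theorem}\label{T:prod}
For every elliptic Fekete configuration, every $p\in\Sph$ and every $i$,
\[
H(p)\asymp\sqrt d\,\dist(p,\omega_d)\,e^{-\kappa d},\qquad
P_i\asymp\sqrt d\,e^{-\kappa d}.
\]
In particular, every Fekete family is log-balanced.
\end{theorem}

\begin{corollary}\label{C:cond}
For every elliptic Fekete configuration,
\[
\mathcal Q(\omega_d)\asymp I_d^{1/2}\asymp e^{-\kappa d},\qquad
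\mu(f,z_i)\asymp\sqrt d\quad(1\le i\le d).
\]
\end{corollary}

Every configuration has $\mathcal Q\ge e^{-\kappa d}$. Fekete points therefore solve Wagner's polarization problem \cite{Wa} up to a bounded factor, where \cite[Theorem~2.15]{Et26} loses a factor $\sqrt d$. Both statements are proved in Section~\ref{P:prod}.

\subsection{Riesz estimates and discrepancy}

\begin{theorem}\label{T:riesz}
Let $\omega_d$ be an elliptic Fekete configuration.
\begin{enumerate}
\item[(a)] If $-\frac12<s<2$ and $s\ne0$, then $U_{s,i}=V_sd+O_s(d^{s/2})$ for every $i$.
\item[(b)] If $-2<s<0$, then $V_sd^2-E_s(\omega_d)\asymp_sd^{1+s/2}$. In particular, $D_2(\omega_d)\asymp d^{-3/4}$.
\item[(c)] If $1<\beta<\frac52$, then every $\xi$ in the Sobolev space $H^\beta(\Sph)$ satisfies
\[
\Bigl|\frac1d\sum_i\xi(\hat z_i)-\int\xi\dd\sigma\Bigr|\lesssim_\beta d^{-\beta/2}\|\xi\|_{H^\beta}.
\]
\end{enumerate}
\end{theorem}

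The nodewise remainder in \cite[Theorem~2.6]{Et26} is $\sqrt d$ for $0<s<1$ and $\sqrt d\log d$ for $s=1$. The order in (a) is optimal, by (b) and \cite[Corollary~2.8]{Et26}. Part (b) improves the bound $D_2\lesssim d^{-1/2}$ of \cite[Corollary~2.3]{Et26} to the order of Beck's lower bound \cite{Be}. Explicit sets with this discrepancy were found recently in \cite{BMO}. Part (c) says that Fekete points form QMC designs in the sense of \cite{BSSW}. The experiments in that paper suggest that the range extends to $\beta<3$, which we do not prove. The proof is in Section~\ref{P:prod}.

\subsection{Second-order constants}

For $\alpha>0$, let $\Theta(\alpha)=\sum_{v\in\Lambda}e^{-\pi\alpha|v|^2}$. We use the following special case of \cite[Theorem~1.1]{OAI}.
\begin{enumerate}
\item[(U)] For every periodic set $\mathcal P\subset\R^2$ of density one and every $\alpha>0$, the mean of $\sum_{y\in\mathcal P}e^{-\pi\alpha|x-y|^2}$ over $x\in\mathcal P$ is at least $\Theta(\alpha)$.
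\end{enumerate}
Put $C_s=(4\pi)^{-s/2}\zeta_\Lambda(s)$ for $s\ne2$, and $C_2=\lim_{s\uparrow2}(V_s+C_s)=-0.085768\ldots$. Let $\mathcal E_s(d)$ be the infimum of $E_s$ if $s>0$, and its supremum if $s<0$.

\begin{theorem}\label{T:sharp}
Assume {\rm(U)}. Along every family of elliptic Fekete configurations,
\[
E_s(\omega_d)=
\begin{cases}
V_sd^2+C_sd^{1+s/2}+o(d^{1+s/2}),&-2<s<2,\ s\ne0,\\
\frac14d^2\log d+C_2d^2+o(d^2),&s=2,\\
C_sd^{1+s/2}+o(d^{1+s/2}),&s>2,
\end{cases}
\]
and $\mathcal E_s(d)$ has the same expansions. Moreover, for every $\varepsilon>0$, all but $o(d)$ nodes satisfy
\[
\Bigl|\frac{P_i}{\sqrt d\,e^{-\kappa d}}-e^{-C_{\rm conj}}\Bigr|<\varepsilon .
\]
\end{theorem}

For $-2<s\le2$, these are the expansions of $\mathcal E_s(d)$ conjectured in \cite{BHS}. They replace the upper and lower bounds of \cite[Corollary~2.8 and Proposition~2.9]{Et26} by limits. For instance, $C_1=-1.1061\ldots$, while the bounds there are $-1.1283\ldots$ and $-1.0021\ldots$. By \eqref{stol}, Fekete points also attain the least possible $L^2$ discrepancy asymptotically, namely $(0.44679\ldots+o(1))d^{-3/4}$.

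The upper bound for $\mathcal E_2(d)$ is due to Steinerberger \cite{Ste}, and the equality $C_{\log}=C_{\rm conj}$ to the work accompanying \cite{OAI}. The passage from Gaussians to long-range energies follows Petrache and Serfaty \cite{PS}. A related deduction of hexagonal order on the sphere appears in \cite[Appendix~B]{Ch}. Negative exponents and individual nodes require control of large scales, which Theorem~\ref{T:lin} supplies. The proof is in Section~\ref{P:sharp}.

\section{Fekete configurations as electrostatic equilibria}\label{S:el}

In this section and in Sections~\ref{P:tech} and~\ref{P:lin}, $\omega_d$ is a Fekete configuration and $d$ exceeds a large universal constant.

Let $L=\sqrt{d/4\pi}$ and $S=L\Sph$, so that $S$ has area $d$. Put $x_i=L\hat z_i$ and $X=\{x_1,\dots,x_d\}$. On $S$, integrals are taken with respect to area, and $\dist$ and $B(x,r)$ refer to geodesic distance. By Theorem~\ref{T:sep}, the nodes are more than $3/4$ apart. By \eqref{cover}, every point lies within a universal distance $\rho_0$ of a node. The Green function
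\[
g(x,y)=-\log(\|x-y\|/L)-\kappa
\]
has mean zero and satisfies $-\Delta g(\cdot,y)=2\pi(\delta_y-1/d)$.

Let $\eta=1/10$. Let $\theta_y$ be the probability density proportional to a fixed smooth, nonnegative function of $\dist(\cdot,y)$ that is constant near $0$ and supported in $[0,\eta)$. Call a finite set $Y\subset S$ \emph{admissible} if its points are at least $2\eta$ apart, and write $\varrho_Y=\sum_{y\in Y}\theta_y$. The smoothed potential of $X$ is
\[
u(x)=\int g(x,\cdot)\varrho_X,\qquad -\Delta u=2\pi(\varrho_X-1).
\]
For a vector field $v$, put $\mathcal B_i(v)=\int v\cdot\nabla u\,\theta_{x_i}$.

We use Lambert's equal-area coordinates about an arbitrary axis:
\[
x=\bigl(\sqrt{L^2-b^2}\cos(a/L),\ \sqrt{L^2-b^2}\sin(a/L),\ b\bigr),\qquad |a|,|b|<L/2.
\]
The metric is $\lambda\,\mathrm da^2+\lambda^{-1}\mathrm db^2$, where $\lambda=1-b^2/L^2\in[\frac34,1]$. The area element is $\mathrm da\,\mathrm db$, so divergences are computed as in the plane. Translations in $a$ are rotations of $S$. For every constant $c$, the symmetric part of $\nabla\bigl((b-c)\partial_a\bigr)$ is the traceless tensor $\mathsf D$ given by
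\[
\mathsf D(v,v)=\lambda\,v^av^b,\qquad v=v^a\partial_a+v^b\partial_b.
\]
We write $\Omega=\{|a|,|b|\le L/4\}$.

\section{Proofs}\label{S:proofs}

\subsection{Separation}\label{P:sep}

\begin{proof}[Proof of Theorem~\ref{T:sep}]
Represent the nodes by unit vectors $v_k=(a_k,b_k)\in\C^2$, so that $\|\hat z_i-\hat z_j\|=2|\det(v_i,v_j)|$. Let $\hat z_1,\hat z_2$ be a closest pair. After a rotation,
\[
v_1=(\cos\vartheta,\sin\vartheta),\qquad v_2=(\cos\vartheta,-\sin\vartheta),\qquad 0<\vartheta\le\pi/4.
\]
Their stereographic coordinates are $\pm r$, where $r=\tan\vartheta$, and $\delta=2\sin2\vartheta=4r/(1+r^2)$.

\emph{Global minimizers.} Put $h(z)=\prod_{k\ge3}(a_kz-b_k)$. If the pair is moved to the coordinates $z$ and $-z$, the product of all distances becomes a constant multiple of
\[
|h(z)h(-z)|\,w(|z|),\qquad w(t)=t(1+t^2)^{1-d}.
\]
This is largest at $z=r$. The function $w$ is strictly increasing on $[0,r_0]$, where $r_0=(2d-3)^{-1/2}$. If $r<r_0$, the maximum modulus principle gives a point $z$ with $|z|=r_0$ and $|h(z)h(-z)|\ge|h(r)h(-r)|>0$, a contradiction. Hence $r_0\le r\le1$, and
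\[
\delta\ge\frac{4r_0}{1+r_0^2}=\frac{2\sqrt{2d-3}}{d-1}.
\]
This is at least $\sqrt{8/d}$, since $d(2d-3)\ge2(d-1)^2$.

\emph{Local minimizers.} We start from the second variation in \cite[proof of Theorem~2.4]{Et26}. Let $n=d-1$, $w_k=(-\overline{b_k},\overline{a_k})$, and
\[
\mathcal L(\zeta)=\sum_{i<j}\log\det(v_i+\zeta_iw_i,v_j+\zeta_jw_j).
\]
The function $\operatorname{Re}\mathcal L-\frac n2\sum\log(1+|\zeta_i|^2)$ has a local maximum at $0$. So $\mathcal L$ is critical at $0$, and its complex Hessian $A$ satisfies $|\zeta^TA\zeta|\le n\|\zeta\|^2$. By polarization, each column of $A$ has norm at most $n$. With $p_{ij}=\det(w_i,v_j)/\det(v_i,v_j)$, differentiation gives
\[
\sum_{j\ne i}p_{ij}=0,\qquad A_{ii}=-\sum_{j\ne i}p_{ij}^2,\qquad A_{ij}=\det(v_i,v_j)^{-2}\quad(i\ne j).
\]
Put $x=A_{12}=4/\delta^2$ and $m=\frac12\operatorname{Re}(A_{11}+A_{22})$. We have $p_{12}=-p_{21}=\cot2\vartheta$ and $\cot^22\vartheta=x-1$. For $k\ge3$, direct computation gives
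\[
p_{1k}-p_{2k}=-e_k\sin2\vartheta,\qquad 1+p_{1k}p_{2k}=e_k\cos2\vartheta,\qquad
e_k:=\frac{a_k^2+b_k^2}{\det(v_1,v_k)\det(v_2,v_k)}.
\]
Summing the first identity gives $\sum e_k\sin2\vartheta=2\cot2\vartheta$. The second then gives $\sum_{k\ge3}p_{1k}p_{2k}=2(x-1)-(d-2)$. Consequently
\[
A_{11}+A_{22}=2(d+1)-6x-x^{-1}\sum_{k\ge3}e_k^2.
\]
Since $|e_k|^2\le|A_{1k}A_{2k}|\le\frac12(|A_{1k}|^2+|A_{2k}|^2)$, the column bounds give $\sum|e_k|^2\le n^2-x^2-m^2$. Therefore $2x(m+3x-d-1)\le n^2-x^2-m^2$, that is,
\[
(m+x)^2+6x^2-2(d+1)x\le n^2.
\]
The vector $\zeta=(1,-1,0,\dots,0)$ shows that $m\ge x-n$. If $x\ge n/2$, then $m+x\ge2x-n\ge0$, and the last display yields $x\le(3d-1)/5$. This bound also holds if $x<n/2$, and it is equivalent to the claim.
\end{proof}

\subsection{Technical lemmas}\label{P:tech}

\begin{lemma}\label{L:basic}
The potential $u$ has the following properties.
\begin{enumerate}
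\item[(a)] If $Y$ is admissible, $\#Y=d$, and $F\in L^2$ satisfies $-\dv F=2\pi(\varrho_Y-1)$, then $\int|F|^2\ge\int|\nabla u|^2$.
\item[(b)] $\mathcal B_i(K)=0$ for every $i$ and every Killing field $K$.
\item[(c)] $|\nabla u|+|\nabla^2u|\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Away from its pole, $g$ has constant Laplacian. Averaging over circles therefore gives
\begin{equation}\label{newton}
\int g(x,\cdot)\theta_y=g(x,y)+c_0,\qquad x\notin B(y,\eta),
\end{equation}
with $c_0$ independent of $x$ and $y$. Let $u_Y$ be the smoothed potential of an admissible set $Y$ of $d$ points. By \eqref{newton}, $\frac1{2\pi}\int|\nabla u_Y|^2=\iint g\,\varrho_Y\varrho_Y$ differs from $E_{\log}(Y/L)$ by a constant depending only on $d$. It is thus smallest for $Y=X$. Since $\nabla u_Y$ is the orthogonal projection of $F$ onto gradients, (a) follows.

Moving only $x_i$ along the flow of $K$ changes $\int|\nabla u_Y|^2$ at the rate $4\pi\mathcal B_i(K)$. This proves (b).

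For (c), fix $x$, choose a node $x_j$ within $\rho_0$ of it, and let $B=B(x_j,\rho_0+2)$. By minimality, $h_j=\sum_{k\ne j}g(\cdot,x_k)$ is smallest at $x_j$. Also $\Delta h_j\le2\pi$. Hence the nonnegative function $h_j-h_j(x_j)$ has bounded averages on the circles in $B$ centered at $x_j$, and so has bounded norm in $L^1(B)$. By \eqref{newton} and separation, $u-h_j$ differs from a constant by $O(1)$ in $L^1(B)$. The same is then true of $u$. As $\Delta u$ is bounded in $C^1$, interior elliptic estimates give (c).
\end{proof}

\begin{lemma}\label{L:mom}
There are symmetric tensors $M_i$ at $x_i$, with $|M_i|\lesssim1$ and with a trace $m$ independent of $i$, such that every $C^2$ vector field $v$ satisfies
\[
\mathcal B_i(v)=M_i:\nabla v(x_i)+O\Bigl(L^{-2}|v(x_i)|+\sup_{B(x_i,\eta)}|\nabla^2v|\Bigr).
\]
\end{lemma}

\begin{proof}
Write $x=\exp_{x_i}y$, and identify tangent spaces by parallel transport along the radii. Put $f_i=\int\nabla u\,\theta_{x_i}$ and $M_i=\int y\otimes\nabla u\,\theta_{x_i}$. Taylor's formula and Lemma~\ref{L:basic}(c) give
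\[
\mathcal B_i(v)=f_i\cdot v(x_i)+M_i:\nabla v(x_i)+O(\sup|\nabla^2v|).
\]
Given a unit vector $e$, the Killing field with $K(x_i)=e$ and $\nabla K(x_i)=0$ has $|\nabla^2K|\lesssim L^{-2}$. So $|f_i|\lesssim L^{-2}$ by Lemma~\ref{L:basic}(b).

The antisymmetric part of $M_i$ is the integral of the angular derivative of $u$ against a radial weight, and vanishes. The trace is $\int|y|\,\partial_ru\,\theta_{x_i}$. It depends only on the flux of $\nabla u$ through the circles of radius at most $\eta$ about $x_i$. These fluxes are the same for all $i$, because $\Delta u=2\pi(1-\theta_{x_i})$ on $B(x_i,\eta)$.
\end{proof}

For a bounded Borel field $\mathsf A$ of traceless symmetric tensors, define the \emph{stress}
\[
\Sigma(\mathsf A)=\int\mathsf A(\nabla u,\nabla u)-2\pi\sum_iM_i:\mathsf A(x_i).
\]
The next lemma is a zero-temperature Ward identity.

\begin{lemma}\label{L:ward}
Let $1\le R\le L$. Let $\xi\in C^4(S)$ be supported in a ball of radius $R$, with $|\nabla^k\xi|\le R^{-k}$ for $0\le k\le4$, and let $\mathsf A$ be the traceless part of $\nabla^2\xi$. Then
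\[
4\pi^2\Bigl(\sum_i\xi(x_i)-\int\xi\Bigr)=-\Sigma(\mathsf A)+O(R^{-1}).
\]
\end{lemma}

\begin{proof}
The tensor $T=\nabla u\otimes\nabla u-\frac12|\nabla u|^2\mathrm{Id}$ satisfies $\dv T=\Delta u\,\nabla u$. Testing against $\nabla\xi$ gives
\[
\int\mathsf A(\nabla u,\nabla u)=2\pi\int(\varrho_X-1)\nabla u\cdot\nabla\xi
=2\pi\sum_i\mathcal B_i(\nabla\xi)-4\pi^2\int\xi(\varrho_X-1).
\]
Only $O(R^2)$ nodes contribute. Lemma~\ref{L:mom} therefore gives
\[
4\pi^2\int\xi(\varrho_X-1)=-\Sigma(\mathsf A)+\pi m\sum_i\Delta\xi(x_i)+O(R^{-1}).
\]
By radial symmetry, $\int\xi\,\theta_{x_i}=\xi(x_i)+c_1\Delta\xi(x_i)+O(R^{-3})$, with $c_1$ bounded and independent of $i$. It remains to bound $\sum\Delta\xi(x_i)$. Since $\int\Delta\xi=0$ and $|\nabla\Delta\xi|\lesssim R^{-3}$,
\[
\sum_i\Delta\xi(x_i)=\int\Delta\xi\,(\varrho_X-1)+O(R^{-1})
=\frac1{2\pi}\int\nabla\Delta\xi\cdot\nabla u+O(R^{-1})=O(R^{-1}).\qedhere
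\]
\end{proof}

The following screening lemma shows that a seam can be repaired at a cost proportional to its length.

\begin{lemma}\label{L:repair}
Let $R\ge1$, and let $\Gamma\subset\Omega$ be a connected union of five closed segments in the coordinates $(a,b)$, each of length at most $2R$. Let $F$ be a vector field that is $C^1$ on $S\setminus\Gamma$, with $|F|+|\dv F|\lesssim1$ there. Suppose that, for some admissible set $Y$,
\[
-\dv F=2\pi(\varrho_Y-1)\qquad\text{wherever }\dist(\cdot,\Gamma)\ge3.
\]
Then $\int|F|^2\ge\int|\nabla u|^2-O(R)$.
\end{lemma}

\begin{proof}
Let $\chi=\min\{1,(\dist(\cdot,\Gamma)-1)_+\}$. Take a grid of half-open coordinate squares of side $W$, a large constant fixed below. Let $\mathcal C$ be the family of squares meeting $\{\dist(\cdot,\Gamma)\le3\}$, and let $U$ be their union. There are $O(R)$ such squares, and for large $d$ their concentric triples $3q$ lie in the chart. Put $Y_0=Y\setminus U$ and
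\[
\phi=1-\varrho_{Y_0}-\tfrac1{2\pi}\dv(\chi F).
\]
This function is bounded and equals $\varrho_{Y\cap U}$ outside $U$. Hence $\phi=\sum_{q\in\mathcal C}\phi_q$, where
\[
\phi_q=\one_q\,\phi+\one_{S\setminus U}\,\varrho_{Y\cap q}.
\]
The masses $m_q=\int\phi_q$ add up to the integer $d-\#Y_0$. The flux of $\chi F$ through $\partial q$ is $O(W)$, and only $O(W)$ points of $Y$ lie within $\eta$ of $\partial q$. Thus $m_q=W^2+O(W)$, with a constant independent of $W$.

We round these masses to integers. Join two squares of $\mathcal C$ when their closures meet. The resulting graph is connected, so it has a rooted spanning tree. Let $f_q$ be the fractional part of the total mass of $q$ and its descendants. It vanishes at the root. With $q'$ running over the children of $q$, the numbers
\[
n_q=m_q-f_q+\sum_{q'}f_{q'}
\]
are integers, add up to $d-\#Y_0$, and satisfy $|n_q-m_q|\le8$. Fix $W\ge10$ so large that $0\le n_q\le2W^2$. Choose a set $Z_q$ of $n_q$ points of $\frac13\mathbb Z^2$ in $q$, at coordinate distance at least $1$ from $\partial q$. Then $Y'=Y_0\cup\bigcup_qZ_q$ is admissible and has $d$ points.

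The function
\[
k_q=\varrho_{Z_q}-\phi_q+W^{-2}\Bigl(f_q\one_q-\sum_{q'}f_{q'}\one_{q'}\Bigr)
\]
is bounded, has integral zero, and is supported in $3q$. The flat Neumann problem on $3q$ gives a field $G_q$ supported there, with $-\dv G_q=2\pi k_q$ on $S$ and $\|G_q\|_{L^2}\lesssim1$. Since $\sum k_q=\sum\varrho_{Z_q}-\phi$, the field $F'=\chi F+\sum G_q$ satisfies $-\dv F'=2\pi(\varrho_{Y'}-1)$.

The sets $3q$ have bounded overlap and total area $O(R)$, and $F'=F$ outside them. So $\int|F'|^2\le\int|F|^2+O(R)$. Apply Lemma~\ref{L:basic}(a).
\end{proof}

\subsection{Shears and linear statistics}\label{P:lin}

\begin{lemma}\label{L:shear}
Let $1\le R\le L$, and let $Q=[a_0,a_0+\ell_1)\times[b_0,b_0+\ell_2)\subset\Omega$, with $\ell_1,\ell_2\le R$. Then $|\Sigma(\one_Q\mathsf D)|\lesssim R^{3/2}$.
\end{lemma}

\begin{proof}
We always have $|\Sigma(\one_Q\mathsf D)|\lesssim(\ell_1+1)(\ell_2+1)$. So we may assume that $R$ is large and $\ell_1>R^{1/2}$. Let $t=\pm R^{-1/2}$, so that $|t|\ell_2<\ell_1$.

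\emph{Step 1: shear, cut and paste.} Let $\Phi$ be the identity outside $Q$. On $Q$, let $\Phi(a,b)=(a',b)$, where
\[
a'\equiv a+t(b-b_0)\pmod{\ell_1},\qquad a'\in[a_0,a_0+\ell_1).
\]
This is an area-preserving bijection of $S$. Let $\Gamma$ be the union of $\partial Q$ and the image of the left side of $Q$. It is a connected union of five segments. On each component of $S\setminus\Gamma$, the map $\Phi^{-1}$ is the identity or a shear, and it distorts lengths by a factor $1+O(t)$.

Off $\Gamma$, define $F_0=\Phi_*\nabla u$, that is, $F_0\circ\Phi=\mathrm d\Phi(\nabla u)$. Because $\Phi$ preserves area,
\[
-\dv F_0=2\pi(\varrho_X\circ\Phi^{-1}-1)\qquad\text{off }\Gamma.
\]
On $Q$ we have $|\mathrm d\Phi(v)|^2=\lambda(v^a+tv^b)^2+\lambda^{-1}(v^b)^2$. Hence
\begin{equation}\label{F0}
\int|F_0|^2=\int|\nabla u|^2+2t\int_Q\mathsf D(\nabla u,\nabla u)+O(t^2R^2).
\end{equation}

\emph{Step 2: restore the shape of the charges.} Put $y_i=\Phi(x_i)$. Call $i$ \emph{retained} if $\dist(y_i,\Gamma)\ge2$, and let $Y$ be the set of retained $y_i$. By the distortion bound, all but $O(R)$ indices are retained, and the points of $Y$ are at least $1/2$ apart.

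Let $i$ be retained, with $x_i=(a_i,b_i)\in Q$. On $B(x_i,1)$ we have $\Phi=\tau_i\circ\Phi_i$, where $\Phi_i(a,b)=(a+t(b-b_i),b)$ and $\tau_i$ is the translation in $a$ taking $x_i$ to $y_i$. Set $v_i=(b-b_i)\partial_a$ and
\[
G_i=-2\pi\Bigl(\int_0^t\theta_{x_i}\bigl(a-s(b-b_i),b\bigr)\dd s\Bigr)v_i .
\]
This field is supported in $B(x_i,2\eta)$, and
\[
-\dv G_i=2\pi(\theta_{x_i}-\theta_{x_i}\circ\Phi_i^{-1}),\qquad
G_i=-2\pi t\,\theta_{x_i}v_i+O(t^2).
\]
Since $\tau_i$ is an isometry, adding $\tau_{i*}G_i$ to $F_0$ replaces the charge $\theta_{x_i}\circ\Phi^{-1}$ by $\theta_{y_i}$. Let $F=F_0+\sum\tau_{i*}G_i$, summed over the retained $i$ with $x_i\in Q$. If $\theta_{x_i}\circ\Phi^{-1}$ is nonzero at a point at distance at least $3$ from $\Gamma$, then $y_i$ is within $2\eta$ of that point, so $i$ is retained. Thus $F$, $Y$ and $\Gamma$ satisfy the hypotheses of Lemma~\ref{L:repair}.

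\emph{Step 3: compare energies.} By Lemma~\ref{L:basic}(c), $\Phi_{i*}\nabla u=\nabla u+O(t)$ on $B(x_i,2\eta)$. Also $v_i(x_i)=0$, and $|\nabla^2v_i|\lesssim1/L$ on that ball. Lemma~\ref{L:mom} gives
\[
\int F_0\cdot\tau_{i*}G_i=-2\pi t\,\mathcal B_i(v_i)+O(t^2)
=-2\pi t\,M_i:\mathsf D(x_i)+O(t^2+|t|/L).
\]
The fields $\tau_{i*}G_i$ have disjoint supports, and $\int|G_i|^2\lesssim t^2$. There are $O(R^2)$ of them. The nodes that are not retained contribute $O(R)$ to $\Sigma(\one_Q\mathsf D)$. Together with \eqref{F0}, this gives
\[
\int|F|^2=\int|\nabla u|^2+2t\,\Sigma(\one_Q\mathsf D)+O\bigl(t^2R^2+|t|R^2/L+|t|R\bigr).
\]
The error is $O(R)$, so Lemma~\ref{L:repair} yields $t\,\Sigma(\one_Q\mathsf D)\ge-O(R)$. Both signs of $t$ are allowed, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lin}]
If $r\sqrt d$ is bounded, and in particular if $d$ is bounded, the claim follows from separation. A partition of unity reduces the remaining case to $r\le c$, for a small universal $c$. Transfer $\xi$ to $S$, where it is supported in a ball $B(p,R)$ with $R=rL\ge1$. By Lemma~\ref{L:ward}, it suffices to show that $|\Sigma(\mathsf A)|\lesssim R^{-1/2}$.

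Take two Lambert charts centered at $p$ whose axes make an angle $\pi/4$. Their tensors $\mathsf D$ and $\mathsf D'$ form an orthogonal basis of the traceless symmetric tensors at $p$. They are rescalings of fixed smooth tensor fields on the unit sphere. For small $c$, they therefore form a frame on $B(p,cL)$ whose dual frame has $k$-th derivatives $O(L^{-k})$. Consequently
\[
\mathsf A=\psi\mathsf D+\psi'\mathsf D',\qquad|\nabla^k\psi|+|\nabla^k\psi'|\lesssim R^{-2-k}\quad(0\le k\le2).
\]
In the first chart, $\psi$ is supported in $(-2R,2R)^2\subset\Omega$, so
\[
\psi=\iint\partial_a\partial_b\psi(a',b')\,\one_{[a',2R)\times[b',2R)}\dd a'\dd b'.
\]
Lemma~\ref{L:shear} and Fubini's theorem give $|\Sigma(\psi\mathsf D)|\lesssim R^{-4}\cdot R^2\cdot R^{3/2}=R^{-1/2}$. The second chart treats $\psi'\mathsf D'$ in the same way.
\end{proof}

\subsection{Products and Riesz estimates}\label{P:prod}

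We return to the unit sphere and to arbitrary $d\ge2$. For any configuration, let $\nu=\sum\delta_{\hat z_j}-d\sigma$. For $\alpha>0$, put $t=\alpha d/4$ and
\begin{align*}
N_\alpha(p)&=\int e^{-t\|p-q\|^2}\dd\nu(q)=\sum_je^{-t\|p-\hat z_j\|^2}-\frac{1-e^{-\alpha d}}\alpha,\\
\Nb(\alpha)&=\frac1d\sum_iN_\alpha(\hat z_i)=\frac1d\iint e^{-t\|p-q\|^2}\dd\nu(p)\dd\nu(q).
\end{align*}

\begin{lemma}\label{L:gauss}
Every configuration has $\Nb(\alpha)\ge\max\{0,1-1/\alpha\}$. For a Fekete configuration, there is a universal $c>0$ such that, for all $\alpha>0$,
\begin{gather}
\sum_{j\ne i}e^{-t\|\hat z_i-\hat z_j\|^2}\lesssim\frac{e^{-c\alpha}}\alpha,\qquad
|N_\alpha(\hat z_i)-1|\lesssim\frac1\alpha,\label{G1}\\
|N_\alpha(p)|\lesssim\min\{1,\alpha^{1/4}\},\label{G2}\\
\Nb(\alpha)\lesssim\alpha\max\{\alpha,1/d\}^{1/2}.\label{G3}
\end{gather}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{series}
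d\,\Nb(\alpha)=e^{-2t}\sum_{k\ge1}\frac{(2t)^k}{k!}\iint\langle p,q\rangle^k\dd\nu\dd\nu ,
\end{equation}
and every term is nonnegative. Keeping only the term $j=i$ in $N_\alpha(\hat z_i)$ gives $\Nb\ge1-1/\alpha$.

Separation gives \eqref{G1}, and also \eqref{G2} for $\alpha\ge1$. Let $\alpha\le1$. If $t\le1$, Theorem~\ref{T:lin} applied to $e^{-t\|p-\cdot\|^2}-1$ gives $|N_\alpha|\lesssim td^{-1/4}\lesssim\alpha^{1/4}$. If $t\ge1$, split the Gaussian by a smooth dyadic partition of unity into pieces supported in caps of radii comparable to $2^kt^{-1/2}$, $k\ge0$. The $k$-th piece is $O(e^{-c4^k})$ times a function as in Theorem~\ref{T:lin}. Summing over $k$ proves \eqref{G2}.

For \eqref{G3}, use
\[
e^{-t\|p-q\|^2}=(4t/\pi)^{3/2}\int_{\R^3}e^{-2t\|y-p\|^2}e^{-2t\|y-q\|^2}\dd y,
\]
together with $\|rw-p\|^2=(r-1)^2+r\|w-p\|^2$ for $w\in\Sph$. For $t\ge1$, these identities and \eqref{G2} give
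\[
d\,\Nb(\alpha)=4\pi\Bigl(\frac{4t}\pi\Bigr)^{3/2}\int_0^\infty e^{-4t(r-1)^2}\|N_{2r\alpha}\|_{L^2(\sigma)}^2\,r^2\dd r\lesssim t\,\alpha^{1/2}.
\]
For $t\le1$, \eqref{series} gives $\Nb(\alpha)\le e^2t\,\Nb(4/d)\lesssim\alpha d^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:prod} and Corollary~\ref{C:cond}]
Frullani's formula $-\log x=\int_0^\infty(e^{-tx}-e^{-t})\dd t/t$ gives
\begin{equation}\label{logH}
\log H(p)+\kappa d=-\frac12\int_0^\infty N_\alpha(p)\frac{\mathrm d\alpha}\alpha,\qquad p\notin\omega_d.
\end{equation}
By \eqref{G2}, the integral over $\alpha\le1$ is $O(1)$. The integral over $\alpha\ge1$ is
\[
\sum_jJ\bigl(d\|p-\hat z_j\|^2/4\bigr)+O(1),\qquad J(x)=\int_x^\infty\frac{e^{-y}}y\dd y.
\]
By separation, the nodes other than a nearest one contribute $O(1)$ in total. By \eqref{cover}, the nearest one contributes $-\log\bigl(d\,\dist(p,\omega_d)^2\bigr)+O(1)$. This proves the estimate for $H$. Dividing by $\|p-\hat z_i\|$ and letting $p\to\hat z_i$ gives the estimate for $P_i$.

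Jensen's inequality and \eqref{cover} now give
\[
e^{-\kappa d}\le I_d^{1/2}\le\mathcal Q(\omega_d)\lesssim e^{-\kappa d},
\]
and \eqref{cond} gives $\mu(f,z_i)\asymp\sqrt d$.
\end{proof}

Let $\gamma$ be Euler's constant, so that $J(x)=-\log x-\gamma+o(1)$ as $x\to0$. Letting $p\to\hat z_i$ in \eqref{logH} gives the exact formula
\begin{equation}\label{logP}
-\log\frac{P_i}{\sqrt d\,e^{-\kappa d}}
=\frac12\int_0^\infty\bigl(N_\alpha(\hat z_i)-\one_{\alpha>1}\bigr)\frac{\mathrm d\alpha}\alpha-\frac\gamma2+\log2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:riesz}]
Let $c_s=2^{-s}/\Gamma(s/2)$, which has the sign of $s$ for $s>-2$, $s\ne0$. In this range,
\[
\Gamma(s/2)\,x^{-s/2}=\int_0^\infty(e^{-tx}-\one_{s<0})\,t^{s/2-1}\dd t.
\]
Hence every configuration satisfies, for $0<|s|<2$,
\begin{align}
U_{s,i}-V_sd&=c_sd^{s/2}\int_0^\infty\bigl(N_\alpha(\hat z_i)-\one_{s>0}\bigr)\alpha^{s/2-1}\dd\alpha,\label{Us}\\
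E_s-V_sd^2&=c_sd^{1+s/2}\int_0^\infty\bigl(\Nb(\alpha)-\one_{s>0}\bigr)\alpha^{s/2-1}\dd\alpha.\label{Es}
\end{align}
For $-\frac12<s<2$, the integral in \eqref{Us} is $O_s(1)$, by \eqref{G2} on $(0,1]$ and \eqref{G1} on $[1,\infty)$. This is (a).

For $-2<s<0$, Lemma~\ref{L:gauss} gives $\max\{0,1-1/\alpha\}\le\Nb(\alpha)\lesssim\min\{\alpha,1\}$. So the integral in \eqref{Es} is $\asymp_s1$. With \eqref{stol}, this is (b).

For (c), let $a_\ell=\sum_k(\int Y_{\ell k}\dd\nu)^2$, where the $Y_{\ell k}$ are real spherical harmonics of degree $\ell$, orthonormal in $L^2(\sigma)$. Then $a_0=0$. By the Funk--Hecke formula,
\[
d\,\Nb(\alpha)=\sum_\ell e_\ell(t)a_\ell,\qquad
e_\ell(t)=\int e^{-t\|p-q\|^2}\mathsf P_\ell(\langle p,q\rangle)\dd\sigma(q),
\]
where $\mathsf P_\ell$ is the Legendre polynomial. The Gaussian is positive definite, so $e_\ell(t)\ge0$. The inequality $\mathsf P_\ell(\langle p,q\rangle)\ge1-\ell(\ell+1)\|p-q\|^2/4$ gives
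\[
e_\ell(t)\ge\frac{1-e^{-4t}}{4t}-\frac{\ell(\ell+1)}{16t^2}\ge\frac1{8t},\qquad 2\le\ell(\ell+1)\le t.
\]
By \eqref{G2} and \eqref{G3},
\[
\sum_{\ell(\ell+1)\le t}a_\ell\lesssim td\,\min\{1,(t/d)^{3/2}\},\qquad t\ge2.
\]
Summing over dyadic $t$ gives $\sum_\ell(1+\ell(\ell+1))^{-\beta}a_\ell\lesssim_\beta d^{2-\beta}$ for $1<\beta<\frac52$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Second-order constants}\label{P:sharp}

We write $\Nb_d$ for the function $\Nb$ of $\omega_d$, and set
\[
\Psi_d(\alpha)=\frac1d\sum_{i\ne j}e^{-\pi\alpha\|x_i-x_j\|^2}=\Nb_d(\alpha)-1+\frac{1-e^{-\alpha d}}\alpha,\qquad
N_\Lambda(\alpha)=\Theta(\alpha)-\frac1\alpha,
\]
where again $x_i=L\hat z_i$.

\begin{lemma}\label{L:transfer}
Assume {\rm(U)}. For every family of configurations and every $\alpha>0$,
\[
\liminf_{d\to\infty}\Nb_d(\alpha)\ge N_\Lambda(\alpha).
\]
\end{lemma}

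\begin{proof}
Let $\varphi(r)=r\,\Theta(\alpha/r)$ and $\varphi(0)=0$. This function is continuous and convex on $[0,\infty)$, being a sum of terms $re^{-c/r}$ with $c\ge0$.

Fix a large integer $W$ and put $W'=W+\sqrt W$. For a finite set $Z\subset[0,W]^2$, let $e(Z)=\sum_{x,y\in Z}e^{-\pi\alpha|x-y|^2}$. Cauchy--Schwarz over unit squares gives $(\#Z)^2\lesssim_\alpha W^2e(Z)$. In the periodic set $Z+W'\mathbb Z^2$, the interaction of $Z$ with its translates is $O_\alpha((\#Z)^2e^{-\pi\alpha W})$. Applying (U) after rescaling, we get
\begin{equation}\label{box}
(1+\varepsilon_W)\,e(Z)\ge W'^2\varphi(\#Z/W'^2),
\end{equation}
where $\varepsilon_W$ is independent of $Z$ and tends to $0$ as $W\to\infty$.

Place $[0,W]^2$ in a tangent plane of $S$. Its image under the exponential map has area $A_d$, with $A_d\to W^2$ as $d\to\infty$. Rotate $\{x_i\}$ uniformly at random, and let $Z$ be its preimage in the square. Then $\mathbb E\,\#Z=A_d$. The exponential map does not increase distances, and chords are shorter than arcs. Hence $\mathbb E\,e(Z)\le A_d(1+\Psi_d(\alpha))$. Jensen's inequality in \eqref{box} gives
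\[
(1+\varepsilon_W)A_d\bigl(1+\Psi_d(\alpha)\bigr)\ge W'^2\varphi(A_d/W'^2).
\]
Letting $d\to\infty$ and then $W\to\infty$ gives $\liminf(1+\Psi_d(\alpha))\ge\Theta(\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
The classical Mellin representation of $\zeta_\Lambda$ and its continuation read
\begin{equation}\label{mellin}
C_s=c_s\int_0^\infty\Bigl(N_\Lambda(\alpha)-\one_{s>0}+\frac{\one_{s>2}}\alpha\Bigr)\alpha^{s/2-1}\dd\alpha,\qquad s>-2,\ s\ne0,2.
\end{equation}
Expanding at $s=0$ and at $s=2$ gives
\begin{align}
C_{\rm conj}&=\frac12\int_0^\infty(N_\Lambda-\one_{\alpha>1})\frac{\mathrm d\alpha}\alpha-\frac\gamma2+\log2,\label{C0}\\
4C_2&=\gamma+\int_0^1(N_\Lambda-1)\dd\alpha+\int_1^\infty(\Theta-1)\dd\alpha.\label{C2}
\end{align}

\emph{Step 1: Gaussian energies of Fekete points.} The functions $\Psi_d$ are convex and, by \eqref{G1}, locally bounded on $(0,\infty)$ uniformly in $d$. So every subsequence of $\Nb_d$ has a further subsequence converging to a continuous function $N^*$. By Lemma~\ref{L:transfer}, $N^*\ge N_\Lambda$.

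Average \eqref{logP} over $i$. The left side tends to $C_{\log}$, by \eqref{BS}. On the right we may pass to the limit, by \eqref{G1} and \eqref{G2}. Subtracting \eqref{C0} gives
\[
\int_0^\infty(N^*-N_\Lambda)\frac{\mathrm d\alpha}\alpha=2(C_{\log}-C_{\rm conj})\le0.
\]
Thus $N^*=N_\Lambda$, and $\Nb_d(\alpha)\to N_\Lambda(\alpha)$ for every $\alpha>0$.

\emph{Step 2: Riesz energies.} For $s\ge2$, every configuration satisfies
\[
E_s=c_sd^{1+s/2}\int_0^\infty\Psi_d(\alpha)\,\alpha^{s/2-1}\dd\alpha .
\]
Since $\int_0^1(1-e^{-\alpha d})\dd\alpha/\alpha=\log d+\gamma+o(1)$, the case $s=2$ reads
\[
\frac{4E_2}{d^2}-\log d=\gamma+\int_0^1(\Nb_d-1)\dd\alpha+\int_1^\infty\Psi_d\dd\alpha+o(1).
\]
For Fekete configurations, \eqref{G1} and \eqref{G3} justify dominated convergence in these two formulas and in \eqref{Es}. Comparison with \eqref{mellin} and \eqref{C2} gives the three expansions.

For arbitrary configurations, we still have $\Psi_d\ge0$ and $\Nb_d\ge\max\{0,1-1/\alpha\}$. So Fatou's lemma applies to the same integrals. By Lemma~\ref{L:transfer}, their lower limits are at least the lattice values. As $c_s$ has the sign of $s$, no family improves on the Fekete expansions. This proves the statement about $\mathcal E_s(d)$.

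\emph{Step 3: typical nodes.} By Step~1 and the continuity theorem for Laplace transforms,
\[
\frac1d\sum_{i\ne j}\delta_{\|x_i-x_j\|}\longrightarrow\sum_{v\in\Lambda\setminus\{0\}}\delta_{|v|}\qquad\text{vaguely on }[0,\infty).
\]
Let $\ell$ be the minimal length in $\Lambda$; the next length is $\sqrt3\,\ell$. Call two nodes neighbors if $\|x_i-x_j\|<3\ell/2$. The number of neighbors of a node is bounded by separation, and its mean tends to six. Apart from $o(d)$ exceptional pairs, neighbors are at distance $\ell+o(1)$.

If neither a node nor any of its neighbors belongs to an exceptional pair, then its neighbors are seen from it under angles of at least $\pi/3-o(1)$. So it has at most six. It follows that all but $o(d)$ nodes have exactly six neighbors, each at distance $\ell+o(1)$. Discard every node within distance $r_d$ of a node without this property, where $r_d\to\infty$ so slowly that only $o(d)$ nodes are discarded.

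View the configuration from any sequence of remaining nodes $x_i$. Every subsequential limit is a planar set containing $0$, with minimal distance $\ell$, in which each point has six others at distance $\ell$. These six form a regular hexagon, so the set is a rotation of $\Lambda$. By separation, $N_\alpha(\hat z_i)\to N_\Lambda(\alpha)$ for every $\alpha$. Dominated convergence in \eqref{logP}, justified by \eqref{G1} and \eqref{G2}, and formula \eqref{C0} give
\[
\frac{P_i}{\sqrt d\,e^{-\kappa d}}\longrightarrow e^{-C_{\rm conj}}.
\]
Since the sequence of remaining nodes was arbitrary, the convergence is uniform over them.
\end{proof}

\end{document}
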